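# Gibbs dynamics for the defocusing nonlinear Schrödinger equation on every compact surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Gibbs dynamics of the renormalized defocusing NLS of any odd degree on any smooth compact surface, with or without boundary. The Galerkin approximations converge almost surely, for all times, to a flow that preserves the Gibbs measure. Every solution whose laws have $L^q$ densities, $q>1$, with respect to the free field is given by this flow. In particular, the result covers the disc without radial symmetry.

## 1. Introduction

### 1.1. Previous results

Tzvetkov [Tz1] constructed a flow preserving the Gibbs measure for radial subcubic NLS on the disc. This was part of a program to extend Bourgain's work from the flat torus to other compact manifolds. The radial theory was extended to higher defocusing powers in [Tz2, BB, FW].

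Without radial symmetry the measure lives on distributions, and the nonlinearity must be renormalized. To our knowledge, the best results in this case are the following.

- **Flat tori.** Bourgain [Bo] treated the cubic equation. See [FOSW] for irrational tori and [Li] for a regular potential. Deng, Nahmod and Yue [DNY1] treated all odd degrees.
- **The round sphere.** The second Picard iterate gains no regularity [BCLST]. For the cubic equation, Burq, Camps, Sun and Tzvetkov [BCST1] proved local well-posedness for Gaussian data smoother than the free field. They have announced the Gibbs case [BCST1, BCST2].
- **General surfaces and planar domains.** Burq, Thomann and Tzvetkov [BTT] (cubic) and Oh and Thomann [OT] (all odd degrees) obtained weak solutions by compactness. That method gives no uniqueness, no convergence of the approximations, and no flow.

We prove these three properties on every smooth compact surface and for every odd degree.

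### 1.2. The theorem

Let $M$ be a smooth compact Riemannian surface with smooth, possibly empty, boundary. Let $A=1-\Delta$, with Dirichlet or Neumann conditions. Choose a real orthonormal basis with $Ae_j=\lambda_j^2e_j$, and let $\Pi_N$ be the projector onto $\lambda_j\le N$. Sobolev spaces are defined by powers of $A$, and $\mathcal X=\bigcap_{s>0}H^{-s}$.

The free field $\mu$ is the law on $\mathcal X$ of $\phi=\sum_j g_je_j/\lambda_j$, where the $g_j$ are independent standard complex Gaussians. Put $\sigma_N(x)=\sum_{\lambda_j\le N}e_j(x)^2/\lambda_j^2$. The Wick monomials are
$$W_N^{a,b}(\phi)=\sum_k(-1)^kk!\binom ak\binom bk\sigma_N^k\,(\Pi_N\phi)^{a-k}\,(\overline{\Pi_N\phi})^{b-k}.$$

Fix an integer $m\ge1$. Fix real functions $U_N$, $N=2,3,\dots$, such that for some $c,C>0$
$$\|U_N\|_{L^\infty}\le C\log N,\qquad \|U_N-U_J\|_{L^2}\le CJ^{-c}\quad(N\ge J).\tag{1.1}$$
The usual Wick-ordered equation corresponds to $U_N=0$. Set
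$$\mathcal N_N(\phi)=W_N^{m+1,m}+U_N\Pi_N\phi,\qquad V_N(\phi)=\int_M\Big(\frac{W_N^{m+1,m+1}}{m+1}+U_NW_N^{1,1}\Big).$$
The Galerkin equation
$$i\partial_tu=Au+\Pi_N\mathcal N_N(u)\tag{1.2}$$
is a mass-conserving Hamiltonian ODE on the low modes and is linear on the others. By Liouville's theorem, its global flow $\Phi_N(t)$ preserves the probability measure $\rho_N=Z_N^{-1}e^{-V_N}\mu$.

As shown in Section 2, $\mathcal N_N\to\mathcal N_\infty$ in $\mathcal X$ almost surely. Also, $\rho_N$ converges in total variation to the Gibbs measure $\rho=Z^{-1}e^{-V_\infty}\mu$, which is equivalent to $\mu$. The renormalized NLS is (1.2) with $N=\infty$:
$$i\partial_tu=Au+\mathcal N_\infty(u).\tag{1.3}$$

**Definition.** An *admissible solution of order* $N\le\infty$ is a random $u\in C(\mathbb R;H^{-1})$ with two properties.

1. For some $q>1$, the law of $u(t)$ has a density with respect to $\mu$ that is bounded in $L^q(\mu)$, locally uniformly in $t$.
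2. Almost surely, (1.2) holds after testing against each $e_j$ and integrating in time.

**Theorem 1.** *There are a Borel set $\Sigma\subset\mathcal X$ with $\rho(\Sigma)=1$ and Borel maps $\Phi(t):\Sigma\to\Sigma$, $t\in\mathbb R$, with the following properties.*

*(a) For $\phi\in\Sigma$, $\Phi_N(t)\phi\to\Phi(t)\phi$ in $\mathcal X$, locally uniformly in $t$, and the limit solves (1.3). For almost every $\phi$ and all $T,s>0$, the error in $C([-T,T];H^{-s})$ is $O(N^{-\gamma})$ for some $\gamma=\gamma(\phi,T,s)>0$.*

*(b) The maps $\Phi(t)$ form a one-parameter group and preserve $\rho$.*

*(c) Every admissible solution of (1.3) satisfies, almost surely, $u(t)=\Phi(t)u(0)$ for all $t$.*

The solutions produced by the compactness arguments of [BTT, OT] have the Gibbs law at each time, so (c) applies to them. For the cubic equation, the renormalization can be taken to be a deterministic phase.

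**Corollary 2.** *Let $\bar\sigma_N$ be the mean of $\sigma_N$ over $M$, and let*
$$i\partial_tv_N+\Delta v_N=\Pi_N(|v_N|^2v_N),\qquad v_N(0)=\Pi_N\phi.$$
*For $\mu$-almost every $\phi$, the functions $e^{i(2\bar\sigma_N-1)t}v_N(t)$ converge in $\mathcal X$, locally uniformly in $t\in\mathbb R$. The limit is a flow preserving the corresponding Gibbs measure.*

On the torus, [Bo, DNY1] also decompose the solution into an explicit random part and a smoother remainder. We obtain no such decomposition. Our uniqueness statement concerns random solutions, as in the DiPerna–Lions theory, rather than a deterministic function class.

### 1.3. Method

We regard the Galerkin flow $\Phi_K$ as a numerical scheme for $\Pi_Ku$, with time step $h=K^{-41/40}$, and prove two estimates in $L^2$.

- **Consistency.** One step makes an error at most $hK^{-3\delta}$, for some $\delta>0$.
- **Stability.** Along a typical trajectory, perturbations smaller than $h$ grow at most like $K^{CRt}$. Here $R$ is random, but is independent of $K$ and controlled by very low frequencies.

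A telescoping sum ("Lady Windermere's fan" [HNW]) combines the two. Each term compares two extremely close trajectories, so only the linearized equation matters.

The main difficulty is stability, since Gronwall's lemma gives only $\exp(Ct(\log K)^{2m})$. We reduce the exponent to $\log K$ by a random matrix estimate. The only dispersive input is an averaging lemma, Proposition 5.

The use of invariance to compare truncations with logarithmic losses is due to Bourgain and Bulut [BB], and is related to Yudovich's uniqueness argument. Random tensor estimates were brought into this subject in [DNY2]. Proposition 5 is a quantum form of velocity averaging [GLPS]; see [CHP] for Euclidean estimates of this kind.

## 2. Probabilistic preliminaries

We write $\|\cdot\|$ for the $L^2$ norm and identify functions with multiplication operators. Let $S_L$ be the analogue of $\Pi_L$ for the Neumann condition. For both boundary conditions and $\lambda\ge1$,
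$$\sum_{\lambda\le\lambda_j\le\lambda+1}e_j(x)^2\lesssim\lambda\tag{2.1}$$
uniformly in $x$ [Hö, SS]. Hence $\sigma_N\lesssim\log N$ and
$$\|\Pi_Nf\|_\infty\lesssim N\|f\|,\qquad \|F\Pi_N\|_{HS}+\|FS_N\|_{HS}\lesssim N\|F\|.\tag{2.2}$$

### 2.1. Moments and Wick monomials

For a random variable $X\ge0$, write $X\preceq_Kb$ if
$$\|X\|_{L^p}\le C(p\log K)^Cb\quad\text{for all }p\ge2.$$
This relation is stable under sums, products, averages, and maxima over $K^{O(1)}$ variables. It is also stable under changes of measure with density bounded in $L^q$, $q>1$. If $X$ is the norm of a Banach-valued Gaussian polynomial of bounded degree, hypercontractivity gives $X\preceq_K\mathbb EX$ [dPG, §3.2].

Throughout, $K$ is a large integer, $\ell=\log K$, and $\preceq$ means $\preceq_K$. By Markov's inequality,
$$X\preceq b\quad\Longrightarrow\quad\mathbb P(X>\ell^{C'}b)\le\exp(-\ell^{2m+3}).\tag{2.3}$$
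An event holds *with high probability* (w.h.p.) if its complement has probability at most $Ce^{-c\ell^2}$. An intersection of $K^{O(1)}$ such events again holds w.h.p.

Write $g^+=g$ and $g^-=\bar g$. If $g=n^{-1/2}(g^{(1)}+\dots+g^{(n)})$ with independent copies $g^{(i)}$, then Wick products satisfy
$${:}g_{j_1}^{\pm}\cdots g_{j_n}^{\pm}{:}\;=n^{n/2}\,\mathbb E\big[g_{j_1}^{(1)\pm}\cdots g_{j_n}^{(n)\pm}\,\big|\,g\big].$$
By Jensen's inequality, we may therefore replace a Wick product by a product of independent copies in upper bounds for moments. We call this *decoupling*.

**Lemma 3.** *Let $W=W^{a,b}$ with $a+b\ge1$, and let $2\le J\le N<\infty$. Under $\mu$,*
$$\mathbb E|\langle W_N-W_J,\psi\rangle|^2\lesssim J^{-2}(\log J)^C\|\psi\|^2,\tag{2.4}$$
$$\mathbb E|\langle W_J,\psi\rangle|^2\lesssim(\log J)^C\|\psi\|_{H^{-1}}^2.\tag{2.5}$$

*Proof.* For (2.4) we may assume $N\le2J$, by dyadic summation. After decoupling, $W_N-W_J$ is a telescoping sum of products, each containing a factor $(\Pi_N-\Pi_J)\phi^{(i)\pm}$. Condition on the other factors and use
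$$\mathbb E|\langle(\Pi_N-\Pi_J)\phi,G\rangle|^2\le J^{-2}\|G\|^2.$$
The other factors have pointwise variance $O(\log J)$, which gives (2.4).

For (2.5), the decoupled product lies in the form domain of $A$. So its pairing with $\psi$ equals its $H^1$ inner product with $A^{-1}\psi$. Apply the Leibniz rule and condition on the undifferentiated factors. The fields $\nabla e_j/\lambda_j$ are orthogonal and have norm at most one, so $\mathbb E|\int\nabla\Pi_J\phi\cdot G|^2\le\|G\|^2$. ∎

Lemma 3 and (1.1) give $\|\mathcal N_J\|\preceq_J1$ and, for $N\ge J$,
$$\|\Pi_L(\mathcal N_N-\mathcal N_J)\|\preceq_J \frac LJ+J^{-c},\qquad \|\mathcal N_N-\mathcal N_J\|_{H^{-s}}\preceq_JJ^{-c_s},\qquad |V_N-V_J|\preceq_JJ^{-c}.\tag{2.6}$$
Indeed, it suffices to take $N\le2J$, and then the second bound follows from the first with $L=J^{1/2}$. Thus $\mathcal N_\infty$ and $V_\infty$ exist almost surely, and (2.6) holds also for $N=\infty$. In particular $\|\Pi_J\mathcal N_N\|\preceq_J1$, uniformly in $N\le\infty$.

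We also have $V_J\ge-C(\log J)^{m+1}$. Nelson's argument compares $V_N$ with $V_J$, where $\log J\sim\lambda^{1/(m+1)}$, and gives
$$\mu(V_N<-\lambda)\lesssim\exp\big(-\exp(c\lambda^{1/(m+1)})\big).$$
So $e^{-V_N}\to e^{-V_\infty}$ in every $L^p(\mu)$, $p<\infty$. By Jensen's inequality, $1\le Z_N\le C$.

### 2.2. Bounds uniform in time

Below, constants attached to an admissible solution depend on the time interval, on $q$, and on the $L^q$ bound. They do not depend on its order.

Call a nonnegative function $X$ of $\Pi_{2J}\phi$ *tame* if
$$|X(\phi)-X(\phi')|\le J^C(1+\|\Pi_{2J}\phi\|+\|\Pi_{2J}\phi'\|)^C\,\|\Pi_{2J}(\phi-\phi')\|.$$

**Lemma 4.** *Let $u$ be admissible. Then*
$$\|\partial_t\Pi_Ju\|_{L^2([-T,T];L^2)}\preceq_JJ^2.\tag{2.7}$$
*If $X$ is tame and $X\preceq_Jb$ under $\mu$, with $b\ge J^{-2}$, then $\sup_{|t|\le T}X(u(t))\preceq_Jb$.*

*Proof.* The equation and the preceding fixed-time bounds give (2.7). This controls the $C^{1/2}_tL^2$ seminorm of $\Pi_{2J}u$. The supremum therefore reduces to a maximum over a grid of mesh $J^{-C}$. ∎

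Applying the lemma to $\|\Pi_J\phi\|$ and summing dyadically gives
$$\sup_{|t|\le T}\|(1-\Pi_J)u(t)\|_{H^{-s}}\preceq_JJ^{-s}.\tag{2.8}$$

Put $\nu(J)=\exp\sqrt{\log J}$. For dyadic $J\ge2$ define the tame function
$$\alpha_J(\phi)=\max_{a+b\le2m}\ \sup_{|s|\le1}\Big(\frac{\|W_J^{a,b}\|_\infty}{\nu(J)}+J^{1/4}\big\|S_{J^{1/4}}(W_{2J}^{a,b}-W_J^{a,b})S_{J^{1/4}}\big\|_{op}\Big),$$
where the monomials are evaluated at $e^{-isA}\phi$. Let $\mathcal R=\sup_J\alpha_J$.

The measure $\mu$ is invariant under $e^{-isA}$, and $|W_J(x)|\preceq_J1$ at each point. By (2.4) and (2.2), the operator in the second term has Hilbert–Schmidt norm $\preceq_JJ^{-1/2}$. Suprema over $(s,x)$ again reduce to grids of polynomial size. Hence $\alpha_J\preceq_J\nu(J)^{-1}$.

Since $(\log J)^C/\nu(J)$ is summable over dyadic $J$, Lemma 4 gives
$$\mathbb E\sup_{|t|\le T}\mathcal R(u(t))\le C\tag{2.9}$$
for every admissible solution.

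## 3. An averaging lemma

Let $\mathcal L=L^2([0,\tau]\times M,\tau^{-1}dt\,dx)$. For $F\in\mathcal L$ define
$$\mathcal T^\pm(F)=\frac1\tau\int_0^\tau e^{itA}F(t)e^{\pm itA}\,dt.$$
By (2.2), $\|\mathcal T^\pm(F)\Pi_N\|_{HS}\lesssim N\|F\|_{\mathcal L}$. There is a gain when $F$ oscillates in space.

**Proposition 5.** *Let $\theta=1/1600$. If $1\le L\le N$, $\tau\ge1/(NL^{1/2})$ and $S_LF=0$, then*
$$\|\mathcal T^\pm(F)\Pi_N\|_{HS}\lesssim L^{-\theta}N\|F\|_{\mathcal L}.\tag{3.1}$$

We will use the following consequence, obtained by summing squares over dyadic blocks. If $S_LF=0$, $L\le J\le J'$ and $\tau\ge1/(JL^{1/2})$, then
$$\|\mathcal T^\pm(F)(\Pi_{J'}-\Pi_J)A^{-1/2}\|_{HS}\lesssim(\log J')^{1/2}L^{-\theta}\|F\|_{\mathcal L}.\tag{3.2}$$

*Proof.* Double $M$ across its boundary in normal coordinates, as in [SS], and extend $F$ evenly. The Dirichlet and Neumann operators are the odd and even parts of the operator on the double. We may therefore assume that $M$ is closed, that its metric $\mathrm g$ is Lipschitz, and that $S_L=\Pi_L$.

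The domain of $A$ is then the usual $H^2$. In charts, $A=1-\mathrm g^{ij}\partial_i\partial_j+b\cdot\nabla$ with $b\in L^\infty$, and the volume density $\varrho$ is Lipschitz. For $f=\Pi_Nf$, the Sobolev inequalities give
$$\|f\|_\infty\lesssim N\|f\|,\qquad |f(x)-f(y)|\lesssim N\,(Nd(x,y))^{1/2}\|f\|.\tag{3.3}$$
We will also use $\|FB\|_{HS}\le\|F\|\,\|B\|_{L^2\to L^\infty}$.

A bound of the form (3.1) for all $\tau\in[\tau_0/2,\tau_0]$ implies the same bound for all larger $\tau$, by subdivision and Cauchy–Schwarz. After a dyadic decomposition of $F$, it suffices to treat the following two cases.

**Case A.** *Suppose that $F(t)$ has frequencies in $(L,2L]$, where $L\le N^{7/4}$ and $\tau\ge1/(NL^{1/2})$. Then (3.1) holds.*

We may assume that $L$ is large. Put $R=L^{1/100}$ and $N'=R^{1/8}N$. Let $\Lambda=L$ for the sign $-$, and $\Lambda=L+N'$ for the sign $+$. Put $r=\Lambda^{-1/2}$. Then
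$$\varepsilon:=r+(rN')^{-1}\lesssim L^{-1/14}.$$
By subdivision we may assume $\tau\sim R/(N'\Lambda)$.

*An approximate kernel.* Take a smooth partition of unity $(\chi_Q)$ at scale $r$, with centers $x_Q$. Take cutoffs $\tilde\chi_Q$ at the same scale, equal to one within distance $r$ of $\operatorname{supp}\chi_Q$. Their supports lie in charts and have bounded overlap.

For the moment fix one function $F$ with frequencies in $(L,2L]$, and put $F_Q=\chi_QF$. Then
$$\sum_Q\|F_Q\|_{H^k(\mathbb R^2)}^2\lesssim\Lambda^{2k}\|F\|^2,\qquad k=0,1,2.\tag{3.4}$$
Let $p_Q(\xi)=1+\mathrm g^{ij}(x_Q)\xi_i\xi_j$ and $\omega_Q(\xi,\zeta)=p_Q(\xi+\zeta)\pm p_Q(\xi)$. Fix $\beta\in C_c^\infty(\{|\xi|<1\})$ with $\beta(0)=1$. Define
$$\gamma_Q(t,x,y)=(2\pi)^{-4}\iint e^{ix\cdot\zeta+i(x-y)\cdot\xi+it\omega_Q}\,\widehat{F_Q}(\zeta)\,\beta(\xi/N')\,d\xi\,d\zeta,$$
$$\Gamma_F(t,x,y)=\sum_Q\varrho(x_Q)^{-1}\tilde\chi_Q(x)\tilde\chi_Q(y)\gamma_Q(t,x,y).$$
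At $t=0$, this is the kernel of $F\mathcal I$, where
$$\mathcal If(x)=\sum_Q\chi_Q(x)\int N'^2\check\beta(N'(x-y))\,\tilde\chi_Q(y)\frac{\varrho(y)}{\varrho(x_Q)}f(y)\,dy.$$
By (3.3),
$$\|F(1-\mathcal I)\Pi_N\|_{HS}\lesssim(R^{-1/16}+\varepsilon)N\|F\|.\tag{3.5}$$

*The error from freezing coefficients.* The kernel of $e^{itA}F\mathcal Ie^{\pm itA}$ is $e^{itH}\Gamma_F(0)$, where $H=A_x\pm A_y$. We estimate $(\partial_t-iH)\Gamma_F$ in $L^2(M\times M)$, in units of $N'\|F\|$. By Plancherel and (3.4), we may treat $|\zeta|$ as $O(\Lambda)$. There are three kinds of terms.

1. The cutoff and first-order terms contribute $O(r^{-1}(N'+\Lambda))$.
2. In $(\mathrm g^{ij}(x)-\mathrm g^{ij}(x_Q))(\partial_{x_i}\partial_{x_j}\pm\partial_{y_i}\partial_{y_j})\gamma_Q$, the coefficient is $O(r)$. The symbol of the derivatives is $O(\Lambda(N'+\Lambda))$ for either sign. The contribution is again $O(r^{-1}(N'+\Lambda))$.
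3. In $(\mathrm g^{ij}(y)-\mathrm g^{ij}(x))\partial_{y_i}\partial_{y_j}\gamma_Q$, the coefficient is $O(|x-y|)$. Multiplication by $x-y$ is differentiation in $\xi$, which costs $1/N'+\tau\Lambda\lesssim R/N'$. The contribution is $O(RN')$.

Multiplying by $\tau$ and using Duhamel's formula, we get
$$\|e^{itH}\Gamma_F(0)-\Gamma_F(t)\|_{L^2(M\times M)}\lesssim R^2\varepsilon N'\|F\|,\qquad0\le t\le\tau.\tag{3.6}$$

*The constant coefficient estimate.* Now let $F$ depend on time. By bounded overlap and Plancherel,
$$\Big\|\frac1\tau\int_0^\tau\Gamma_{F(t)}(t)\,dt\Big\|^2\lesssim\sum_Q\iint_{|\xi|\le N'}\Big|\frac1\tau\int_0^\tau e^{it\omega_Q}\widehat{F_Q}(t,\zeta)\,dt\Big|^2d\xi\,d\zeta.\tag{3.7}$$
Fix $\zeta$, and push Lebesgue measure on $\{|\xi|\le N'\}$ forward by $\omega_Q(\cdot,\zeta)$. For the sign $-$ this map is affine, and the image has density $O(N'/|\zeta|)$. For the sign $+$ the level sets are ellipses centered at $-\zeta/2$, and the density is $O(N'/(N'+|\zeta|))$.

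Let $\mathcal Z$ be empty if the sign is $+$ and $L\le N'$. Otherwise $\Lambda\sim L$, and we let $\mathcal Z=\{|\zeta|\le R^{-1/2}L\}$. Outside $\mathcal Z$ the density is $O(R^{1/2}N'/\Lambda)$. By Plancherel in time, this region contributes to (3.7) at most a constant times
$$\frac{R^{1/2}N'}{\Lambda\tau}\|F\|_{\mathcal L}^2\sim R^{-1/2}N'^2\|F\|_{\mathcal L}^2.$$

Suppose that the $\widehat{f_Q}$ are supported in $\mathcal Z$ and $\sum\|f_Q\|^2=1$. Then $\|\sum\varrho^{-1}\chi_Qf_Q\|_{H^1}\lesssim R^{-1/2}L$. Since $\|F(t)\|_{H^{-1}}\le\|F(t)\|/L$, duality gives
$$\sum_Q\int_{\mathcal Z}|\widehat{F_Q}(t,\zeta)|^2\,d\zeta\lesssim R^{-1}\|F(t)\|^2.$$
Thus (3.7) is $O(R^{-1/2}N'^2\|F\|_{\mathcal L}^2)$. Together with (3.5) and (3.6), this yields
$$\|\mathcal T^\pm(F)\Pi_N\|_{HS}\lesssim\big(R^{-1/16}+R^{1/8}(R^2\varepsilon+R^{-1/4})\big)N\|F\|_{\mathcal L}\lesssim L^{-\theta}N\|F\|_{\mathcal L}.$$

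**Case B.** *Suppose that $\Pi_{N^{7/4}}F=0$ and $\tau\ge N^{-2}$. Then $\|\mathcal T^\pm(F)\Pi_N\|_{HS}\lesssim N^{19/20}\|F\|_{\mathcal L}$.*

By subdivision we may assume $\tau\in[N^{-2}/2,N^{-2}]$. Put $N_1=N^{3/2}$ and $r=N^{-11/10}$.

*Output frequencies at most $N_1$.* Let $\gamma(x,y)$ have frequencies at most $N_1$ in $x$ and at most $N$ in $y$. Using the $L^\infty$ bound of (3.3) in the undifferentiated variable, we get $\|\gamma(x,x)\|_{H^1}\lesssim NN_1\|\gamma\|$. By duality,
$$\|\Pi_{N_1}F(t)\Pi_N\|_{HS}\lesssim NN_1\|F(t)\|_{H^{-1}}\le N^{3/4}\|F(t)\|.$$

*Non-concentration.* Let $\|f\|=1$, with $A$-spectrum in $[\lambda^2,\lambda^2+N^2]$ for some $\lambda\ge N_1$. We claim that on every ball $B$ of radius $O(r)$,
$$\int_B|f|^2\lesssim N^{-2/5}.\tag{3.8}$$
We may take $f$ real. Use coordinates centered in $B$ with $\mathrm g(0)=I$. Then
$$-\partial_i(\kappa^{ij}\partial_jf)-\lambda^2\varrho f=O_{L^2}(N^2),\qquad\kappa^{ij}=\varrho\,\mathrm g^{ij}=\delta^{ij}+O(|x|).$$
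Let $X=\chi(x)\,x/\sqrt{r^2+|x|^2}$, where $\chi$ is a fixed cutoff equal to one near $0$. Multiply the equation by $2X\cdot\nabla f+(\operatorname{div}X)f$ and integrate by parts:
$$2\int\kappa^{ij}\partial_iX^k\,\partial_jf\,\partial_kf=\int(X\cdot\nabla\kappa^{ij})\partial_if\,\partial_jf-\int\kappa^{ij}(\partial_i\operatorname{div}X)f\,\partial_jf-\lambda^2\int(X\cdot\nabla\varrho)f^2+O(N^2\lambda).$$
We have $|X|+|x||\nabla X|\lesssim1$ and $|\nabla^2X|\lesssim r^{-2}$. Where $\chi=1$, the matrix $\nabla X$ is positive, and on $2B$ it is at least $c/r$. Hence
$$r^{-1}\int_{2B}|\nabla f|^2\lesssim\lambda^2+\lambda r^{-2}.$$
Multiplying the equation by $f$ times a cutoff at scale $r$ gives
$$\lambda^2\int_Bf^2\lesssim\int_{2B}|\nabla f|^2+\lambda/r+N^2.$$
So $\int_Bf^2\lesssim r+1/(r\lambda)$, which proves (3.8).

Now split any $f=(1-\Pi_{N_1})f$ into such spectral windows. Majorize $1_{[0,\tau]}$ by a nonnegative function of integral $O(\tau)$ whose Fourier transform is supported in $[-N^2,N^2]$. Each window then interacts with only $O(1)$ others, and (3.8) gives
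$$\|1_Be^{-itA}f\|_{\mathcal L}\lesssim N^{-1/5}\|f\|.\tag{3.9}$$

*Output frequencies above $N_1$.* Expand $e^{\pm itA}\Pi_N$ in its power series and absorb the factors $(tN^2)^k\le1$ into $F$. It then suffices to bound $Y\Pi_N$, where
$$Y=(1-\Pi_{N_1})\frac1\tau\int_0^\tau e^{itA}F(t)\,dt.$$
Partition $M$ into cells $Q$ of diameter $O(r)$ and area $\sim r^2$. Let $E$ be the operator that averages on each cell. By (3.3),
$$\|Y(1-E)\Pi_N\|_{HS}\lesssim N(Nr)^{1/2}\|F\|_{\mathcal L}=N^{19/20}\|F\|_{\mathcal L}.$$
By the dual of (3.9),
$$\|YE\|_{HS}^2=\sum_Q|Q|^{-1}\|Y1_Q\|^2\lesssim r^{-2}N^{-2/5}\sum_Q\|1_QF\|_{\mathcal L}^2=N^{9/5}\|F\|_{\mathcal L}^2.$$
This completes Case B and the proof. ∎

## 4. The averaged linearized interaction

We use the iterated noncommutative Khintchine inequality ([HP]; see [BLNV, Theorem 2.4]). Consider a random bilinear form
$$B=\sum_{\mathbf j}{:}g_{j_1}^\pm\cdots g_{j_k}^\pm{:}\;b_{\mathbf j}$$
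on Hilbert spaces, where all dimensions and index ranges are $K^{O(1)}$. For $I\subset\{1,\dots,k\}$ put
$$\|b\|_I=\sup\Big|\sum_{\mathbf j}b_{\mathbf j}(f_{\mathbf j_I},f'_{\mathbf j_{I^c}})\Big|,$$
where the supremum is over families with $\sum\|f_{\mathbf j_I}\|^2\le1$ and $\sum\|f'_{\mathbf j_{I^c}}\|^2\le1$. The cited inequality bounds the expected norm of the decoupled form by $C\ell^{k/2}\max_I\|b\|_I$. Hence
$$\|B\|\preceq\max_I\|b\|_I.\tag{4.1}$$

**Proposition 6.** *Fix $C_2>0$ and let $\tau=\ell^{-C_2}$. There is a dyadic $J_K\le\ell^C$ such that, with $\mathcal R_K=\max_{J\le J_K}\alpha_J$, the following holds outside a set of $\mu$-measure $O(\exp(-\ell^{2m+3}))$. For all $f,f'$ in the range of $\Pi_K$,*
$$\Big|\frac1\tau\int_0^\tau\!\!\int_MW_K^{m+1,m-1}(e^{-itA}\phi)\;e^{itA}f\;e^{itA}f'\Big|\le C\ell\,\mathcal R_K(\phi)\|f\|\|f'\|.\tag{4.2}$$

*Proof.* Let $L_1\sim\ell^{C_3}$ be dyadic, and put
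$$J_K=L_1^2\ge1/\tau,\qquad S=S_{L_1},\qquad\varepsilon=L_1^{-\theta}.$$
The powers of $\ell$ implicit in $\preceq$ below do not depend on $C_3$. By (2.3), we can therefore fix $C_3$ so large that each quantity shown to be $\preceq\varepsilon$ is at most $1$ outside a set of the permitted measure.

The indices $i,j$ range over the modes with frequency in $(J_K,K]$. Put $\eta_j^\pm=\lambda_j^{-1}e^{\mp it\lambda_j^2}e_j$, so that $z^\pm=\sum g_j^\pm\eta_j^\pm$ are the high part of $e^{-itA}\Pi_K\phi$ and its conjugate. The signs play no role and are mostly omitted. In space-time expressions, the letters $f,f',f_j,\dots$ stand for their evolutions under $e^{itA}$. Write $\operatorname{Av}=\tau^{-1}\int_0^\tau\int_M$.

**Step 1: deterministic bounds.** Let $(f_j)$, $(f_{ij})$ be families in $L^2(M)$ and $(G_j)$ a family in $\mathcal L$, each of $\ell^2$ norm at most one. Let $\|G\|_{\mathcal L}\le1$. Then
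$$\Big\|\sum\eta_jG_j\Big\|_{\mathcal L}\lesssim\ell^{1/2},\tag{4.3}$$
$$\Big\|(1-S_L)\sum\eta_jf_j\Big\|_{\mathcal L}\lesssim\ell^{1/2}L^{-\theta}\qquad(1\le L\le L_1),\tag{4.4}$$
$$\sum\|S(\eta_jG)\|_{\mathcal L}^2\lesssim\varepsilon^2,\qquad\Big\|\sum\eta_j\,SG_j\Big\|_{\mathcal L}\lesssim\varepsilon,\tag{4.5}$$
$$\Big\|\sum\eta_i\eta_jf_{ij}\Big\|_{\mathcal L}\lesssim\ell\varepsilon.\tag{4.6}$$
Here (4.3) is Cauchy–Schwarz at each point, and (4.4) is the dual of (3.2). The first bound in (4.5) follows from $\lambda_j>L_1^2$ and $\|S\circ G(t)\|_{HS}\lesssim L_1\|G(t)\|$. The second is its dual.

For (4.6), put $G_i=\sum_j\eta_jf_{ij}$ and split it as $SG_i+(1-S)G_i$. Use (4.3) and (4.5) for the first part, and (4.3) and (4.4) for the second.

**Step 2: an operator bound without the Khintchine logarithm.** On the range of $\Pi_K$ define $Y_jf=S(\eta_jf)$ and $Yf=S(zf)=\sum g_jY_jf$. These operators take values in a subspace of $\mathcal L$ of dimension $K^{O(1)}$. By (4.3), (4.5) and (2.2) respectively,
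$$\sum\|Y_j^*G\|^2\lesssim\ell,\qquad\Big\|\sum Y_j^*G_j\Big\|\lesssim\varepsilon,\qquad\Big\|\sum c_jY_j\Big\|_{HS}\lesssim\varepsilon\|c\|_{\ell^2}.\tag{4.7}$$

Apply (4.1) to $YY^*-\mathbb EYY^*$, whose coefficients are the forms $\langle Y_j^*G,Y_i^*G'\rangle$. The first two bounds in (4.7) give
$$\Big|\sum\langle Y_j^*G_j,Y_i^*G_i'\rangle\Big|\lesssim\varepsilon^2,\qquad\Big|\sum\langle Y_j^*G_{ij},Y_i^*G'\rangle\Big|\lesssim\varepsilon\ell^{1/2},$$
and the symmetric version of the latter. For the remaining choice of $I$, expand $G_i=\sum c_{in}E_n$ and $G'_j=\sum c'_{jn'}E_{n'}$ in an orthonormal basis. Then
$$\sum_{i,j}\langle Y_j^*G_i,Y_i^*G_j'\rangle=\sum_{n,n'}\Big\langle\sum_j\overline{c'_{jn'}}\,Y_j^*E_n,\ \sum_i\overline{c_{in}}\,Y_i^*E_{n'}\Big\rangle.$$
This is $O(\varepsilon^2)$, by Cauchy–Schwarz and the third bound in (4.7).

Thus $\|YY^*-\mathbb EYY^*\|_{op}\preceq\varepsilon$. The mean $\mathbb EYY^*=\sum Y_jY_j^*$ is controlled by (4.3) and (4.4). So outside the exceptional set,
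$$\|Y\|_{op}\lesssim\ell^{1/2},\qquad\|(1-S_L)Y\|_{op}\lesssim\ell^{1/2}L^{-\theta}+1\quad(1\le L\le L_1).\tag{4.8}$$

**Step 3: expansion in the high modes.** By the binomial formula for Wick products, the form in (4.2) is a finite linear combination of forms
$$B_k(f,f')=\operatorname{Av}\big(\Theta\;{:}z^\pm\cdots z^\pm{:}\;ff'\big),\qquad0\le k\le2m.$$
There are $k$ high factors, and $\Theta=W_{J_K}^{a,b}(e^{-itA}\phi)$ with $a+b=2m-k$. The coefficient $\Theta$ is independent of the high modes, and $\|\Theta\|_\infty\preceq1$. We apply (4.1) conditionally on $\Theta$.

*The case $k\ge3$.* One of $I,I^c$ has at least two elements. Cauchy–Schwarz in $\mathcal L$, (4.6) and (4.3) give $\|b\|_I\lesssim\|\Theta\|_\infty\ell^{k/2}\varepsilon$. So $\|B_k\|\preceq\varepsilon$.

*The case $k=2$.* Subtract two pairings, and consider the coefficients
$$b_{ij}(f,f')=\operatorname{Av}\Big(\Theta\big[\eta_i\eta_jff'-S(\eta_if)S(\eta_jf')-S(\eta_jf)S(\eta_if')\big]\Big).$$
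For families $(f_i),(f'_j)$, the first two terms cancel up to $O(\|\Theta\|_\infty\ell\varepsilon)$, by (4.3) and (4.4). The third is $O(\|\Theta\|_\infty\varepsilon^2)$, by (4.5).

For $(f_{ij})$ and a single $f'$, the first term is controlled by (4.6). The other two are controlled by (4.3) and (4.5). The remaining choices of $I$ are symmetric. Hence this chaos has norm $\preceq\varepsilon$.

Removing the Wick ordering from the subtracted terms changes them by $O(\|\Theta\|_\infty\varepsilon^2)$, again by (4.5). So, up to a form of norm $\preceq\varepsilon$, $B_2$ is a sum of two terms $\operatorname{Av}(\Theta\,Y^\pm f\,Y^\pm f')$.

*The case $k=1$.* Consider the coefficients
$$b_j(f,f')=\operatorname{Av}\big(\Theta\,[\eta_jff'-S(\eta_jf)f'-fS(\eta_jf')]\big).$$
By (4.4) and (4.5), this chaos has norm $\preceq\varepsilon$. Up to this error, $B_1=\operatorname{Av}(\Theta\,[Yf\cdot f'+f\cdot Yf'])$.

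**Step 4: the main terms.** We have $\mathcal R_K\gtrsim1$, $\|\Theta\|_\infty\le\nu(J_K)\mathcal R_K$ and $\nu(J_K)=\ell^{o(1)}$. By (4.8), $B_0$ and the main term of $B_1$ have norm $O(\ell\mathcal R_K)$.

For $B_2$ we use, for dyadic $L\ge2$,
$$\sup_t\|S_L\Theta(t)S_L\|_{op}\lesssim\nu(L^4)\mathcal R_K.\tag{4.9}$$
This is immediate if $L^4\ge J_K$. Otherwise write $W_{J_K}=W_{L^4}+\sum_{L^4\le J<J_K}(W_{2J}-W_J)$ and use the definition of $\alpha_J$.

Let $\|f\|=\|f'\|=1$, and put $G=Y^\pm f$, $G'=Y^\pm f'$. Telescope $\operatorname{Av}(\Theta\,S_LG\,S_LG')$ over dyadic $2\le L\le L_1$. By (4.8) and (4.9),
$$|\operatorname{Av}(\Theta GG')|\lesssim\mathcal R_K\sum_{L\le L_1}\nu(16L^4)\,\ell^{1/2}\big(\ell^{1/2}L^{-\theta}+1\big)\lesssim\ell\,\mathcal R_K.$$
Here we used $\sum_L\nu(16L^4)L^{-\theta}<\infty$ and $\sum_{L\le L_1}\nu(16L^4)=\ell^{o(1)}$. ∎

The quantity $\mathcal R_K$ is stable under polynomially small perturbations. Indeed, $\alpha_J$ is tame, $J_K\le\ell^C$, and $\|\Pi_{2J_K}\phi\|_\infty\le\nu(2J_K)\mathcal R(\phi)$. So for fixed $R,\gamma>0$ and large $K$,
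$$\mathcal R(\phi)\le R,\quad\|\Pi_{2J_K}(\phi-\phi')\|\le K^{-\gamma}\quad\Longrightarrow\quad\mathcal R_K(\phi')\le R+1.\tag{4.10}$$

## 5. Stability of the Galerkin flow

From now on we treat positive times. Negative times follow from the symmetry $u(t)\mapsto\overline{u(-t)}$. Put $h=K^{-41/40}$, and in this section let $v(t)=\Pi_K\Phi_K(t)\phi$.

**Lemma 7.** *There is $C_1$ such that, outside a set of $\rho_K$-measure $O(K\exp(-\ell^{2m+3}))$,*
$$\|v(t)\|_\infty\le\ell^{C_1},\qquad\|v(t+s)-e^{-isA}v(t)\|_\infty\le\ell^{C_1}s^{1/2}\tag{5.1}$$
*for $0\le t\le K$ and $0\le s\le1$.*

*Proof.* We first separate the nonresonant part of the potential. Let $P_k=\Pi_{2^k}-\Pi_{2^{k-1}}$ and
$$D=\sum_{k\ge k'+2}P_k\Pi_KU_K\Pi_KP_{k'},\qquad D'=\Pi_KU_K\Pi_K-D,\qquad Z=\sum_{n\ge0}A^{-n-1}DA^n.$$
Then $AZ-ZA=D$. Estimating block by block gives
$$\|D\|_{op}+\|A^{1/2}D'A^{-1/2}\|_{op}+\|AZ\|_{op}\le\ell^C.$$

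Under $\mu$ we have
$$X(\phi):=\|\Pi_K\phi\|_\infty+\sup_{|s|\le1}\big\|e^{-isA}\big(\Pi_KW_K^{m+1,m}(\phi)+D'\phi\big)\big\|_\infty\preceq1.$$
To see this at a point $(s,x)$, test against $\psi=e^{isA}\Pi_K\delta_x$, for which $\|\psi\|_{H^{-1}}^2=\sigma_K(x)$. Use (2.5) and the bound on $D'$. Then pass to a grid.

Apply Lemma 4 and (2.3) to the stationary Galerkin solution on each unit time interval. Outside a set of the stated measure, $X(v(t))\le\ell^C$ on $[0,K+1]$. In Duhamel's formula, all terms except $Dv$ therefore contribute $O(s\ell^C)$ in $L^\infty$.

The contribution of $Dv$ is $O(s\ell^C)$ in $L^2$. It is $O(\ell^C)$ in $H^2$, because
$$\partial_t(e^{itA}Zv)=ie^{itA}\big(Dv-Z\mathcal N_K(v)\big).$$
The inequality $\|f\|_\infty\lesssim\|f\|^{1/2}\|Af\|^{1/2}$ finishes the proof. ∎

Fix $C_2$ large in terms of $C_1$ and $m$, and take $\tau$ and $\mathcal R_K$ from Proposition 6. Let $\mathcal G_K$ be the set of $\phi$ such that (5.1) holds and (4.2) holds at each of the points $v(n\tau)$, $0\le n\tau\le K$.

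By invariance and Cauchy–Schwarz, $\rho_K(\mathcal G_K^c)\lesssim\exp(-c\ell^{2m+3})$. The polynomial $V_K$ has degree $2m+2$ and is bounded in $L^2(\mu)$. So hypercontractivity gives
$$\mu(\mathcal G_K^c)\le\mu(V_K>\ell^{2m+2})+Z_K\,e^{\ell^{2m+2}}\rho_K(\mathcal G_K^c)\lesssim e^{-c\ell^2}.\tag{5.2}$$

**Proposition 8.** *There is $C_*\ge1$ such that the following holds for large $K$. Let $\phi\in\mathcal G_K$, let $\tilde\phi$ be arbitrary, and put $w(t)=\Pi_K\Phi_K(t)\tilde\phi-v(t)$. Suppose that $R\ge1$, $T_0\le K$, and*
$$\sup_{0\le t\le T_0}\mathcal R_K(v(t))\le R,\qquad2K^{C_*RT_0}\|w(0)\|\le h.$$
*Then $\|w(t)\|\le2K^{C_*Rt}\|w(0)\|$ on $[0,T_0]$.*

*Proof.* We argue for as long as $\|w\|\le2h$. Then $\|w\|_\infty\lesssim K^{-1/40}$ by (2.2), and
$$\mathcal N_K(v+w)-\mathcal N_K(v)=\big((m+1)W_K^{m,m}(v)+U_K\big)w+mW_K^{m+1,m-1}(v)\,\bar w+O(\ell^C|w|^2).$$
The coefficient of $w$ is real. Hence
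$$\frac d{dt}\|w\|^2=2m\operatorname{Im}\int_MW_K^{m+1,m-1}(v)\,\bar w^2+O(\|w\|^2).\tag{5.3}$$
For $t=n\tau$ and $0\le s\le\tau$, Gronwall's lemma and (5.1) give
$$\|w(t+s)-e^{-isA}w(t)\|\le\tau\ell^C\|w(t)\|,$$
$$\big\|W_K^{m+1,m-1}(v(t+s))-W_K^{m+1,m-1}(e^{-isA}v(t))\big\|_\infty\le\tau^{1/2}\ell^C.$$
The exponents $C$ depend only on $C_1$ and $m$.

Integrate (5.3) over one step, make these two replacements, and apply (4.2) with $f=f'=\overline{w(t)}$. Since $C_2$ is large,
$$\|w(t+\tau)\|^2\le\big(1+C\tau\ell R+\tau^{3/2}\ell^C\big)\|w(t)\|^2\le(1+C'\tau\ell R)\|w(t)\|^2.$$
Within a step, the norm at most doubles. Iteration gives the stated bound, which keeps $\|w\|\le h$ and closes the continuity argument. ∎

## 6. The one-step error

**Proposition 9.** *There is $\delta\in(0,1/10)$ with the following property. Let $u$ be admissible of order $N\in[K,\infty]$, and fix $t_0\in[0,T]$. Then w.h.p. $u(t_0)\in\mathcal G_K$, and*
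$$d(t)=\|\Pi_Ku(t_0+t)-\Pi_K\Phi_K(t)u(t_0)\|$$
*satisfies $d(h)\le hK^{-3\delta}$ and $\sup_{[0,h]}d\le1/K$.*

*Proof.* We may take $t_0=0$. By (5.2), $\phi=u(0)$ lies in $\mathcal G_K$ w.h.p. Put
$$v(t)=\Pi_K\Phi_K(t)\phi,\qquad z(t)=e^{-itA}\phi,\qquad J=\min(N,K^2).$$
By Duhamel's formula, Section 2 and (5.1), w.h.p. on $[0,h]$
$$\|\Pi_J(u-z)\|+\|v-\Pi_Kz\|\le h\ell^C,\tag{6.1}$$
and the functions $\Pi_Ju$, $\Pi_Jz$, $\Pi_Kz$, $v$ are bounded by $\ell^C$. This gives the bound on $\sup d$.

Next, $d(h)$ is the norm of $\int_0^he^{itA}\Pi_K(\mathcal N_N(u)-\mathcal N_K(v))\,dt$. By (2.6), replacing $\mathcal N_N(u)$ with $\mathcal N_J(u)$ costs $\preceq hK^{-c}$. By (6.1), replacing $u$ and $v$ with $z$ then costs $h^2\ell^C$. It remains to show that, under $\mu$,
$$\Big\|\frac1h\int_0^he^{itA}\Pi_K\big(\mathcal N_J(z)-\mathcal N_K(z)\big)dt\Big\|\preceq K^{-c}.\tag{6.2}$$
By hypercontractivity, a second moment bound suffices.

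The term $(U_J-U_K)\Pi_Kz$ is handled by (1.1). After decoupling and telescoping, every other term has the form $F\cdot(\Pi_J-\Pi_K)z^\pm$, where $z^+=z$ and $z^-=\bar z$. Here $F$ is independent of $z$ and $\mathbb E\|F\|_{\mathcal L}^2\le\ell^C$, with $\mathcal L$ and $\mathcal T^\pm$ now taken on $[0,h]$. Conditionally on $F$, the second moment of such a term is
$$\|\Pi_K\mathcal T^\mp(F)(\Pi_J-\Pi_K)A^{-1/2}\|_{HS}^2.$$

Let $L=K^{1/20}$, so that $h=1/(KL^{1/2})$. By (3.2), the part $(1-S_L)F$ contributes $O(\ell L^{-2\theta}\|F\|_{\mathcal L}^2)$. For $G=S_LF(t)$ we claim that
$$\|(1-\Pi_K)G\,\Pi_K\|_{HS}^2\lesssim K^{3/2}\|G\|^2.\tag{6.3}$$
By transposition, $S_LF$ then contributes $O(K^{-1/2}\|F\|_{\mathcal L}^2)$, and (6.2) follows.

To prove (6.3), note first that the modes with $K-\sqrt K<\lambda_j\le K$ contribute $O(K^{3/2}\|G\|^2)$, by (2.1). Now let $\lambda_j\le K-\sqrt K$. The function $G$ is smooth and satisfies the Neumann condition, so $Ge_j$ lies in the domain of $A$. By elliptic regularity,
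$$\|(A-\lambda_j^2)(Ge_j)\|\lesssim K\|G\|_{C^2}\lesssim KL^4\|G\|.$$
Since $K^2-\lambda_j^2\ge K^{3/2}$, we get $\|(1-\Pi_K)Ge_j\|\lesssim K^{-1/2}L^4\|G\|$. There are $O(K^2)$ such modes, and $KL^8\le K^{3/2}$. This proves (6.3). ∎

## 7. Proofs of the main results

### 7.1. Comparison of two solutions

**Proposition 10.** *Given $T,s>0$ and $R\ge1$, there is $\gamma>0$ with the following property. Let $u,\tilde u$ be admissible solutions of orders at least $K$, on the same probability space, with $u(0)=\tilde u(0)$. Then w.h.p.*
$$\sup_{|t|\le T}\mathcal R(u(t))\le R\quad\Longrightarrow\quad\sup_{|t|\le T}\|u(t)-\tilde u(t)\|_{H^{-s}}\le K^{-\gamma}.$$

*Proof.* Divide $[0,T]$ into $n$ intervals of length $T_0$, where $C_*(R+1)T_0\le\delta$. Let $I=[t_0,t_0+T_0]$ be one of them. We claim that w.h.p., if $\mathcal R(u)\le R$ on $I$, then
$$\|\Pi_K(u-\tilde u)(t_0)\|\le K^{-2}\quad\Longrightarrow\quad\sup_I\|\Pi_K(u-\tilde u)\|\le K^{-\delta}.\tag{7.1}$$

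W.h.p. the conclusions of Proposition 9 hold for both solutions at all the times $t_j=t_0+jh\in I$. Define
$$v_j(t)=\begin{cases}\Pi_Ku(t),&t\le t_j,\\ \Pi_K\Phi_K(t-t_j)u(t_j),&t\ge t_j,\end{cases}$$
and define $\tilde v_j$ in the same way from $\tilde u$. Let $[t_0,t_*]\subset I$ be the maximal interval on which $\Pi_K\tilde u$ and all the $v_j,\tilde v_j$ stay within $K^{-\delta}$ of $\Pi_Ku$. By (4.10), $\mathcal R_K\le R+1$ along all these curves on $[t_0,t_*]$.

Proposition 8 now applies to each pair of neighboring curves. For $j\ge1$ and $t_j\le t\le t_*$ it gives
$$\|v_j(t)-v_{j-1}(t)\|+\|\tilde v_j(t)-\tilde v_{j-1}(t)\|\le4K^\delta\cdot hK^{-3\delta}.$$
It also gives $\|v_0-\tilde v_0\|\le2K^{\delta-2}$ on $[t_0,t_*]$. On $[t_k,t_k+h]$, Proposition 9 gives $\|\Pi_Ku-v_k\|\le1/K$, and likewise for $\tilde u$.

For $t\le t_*$ in this last interval, sum along the chain
$$\Pi_Ku,\ v_k,\ \dots,\ v_0,\ \tilde v_0,\ \dots,\ \tilde v_k,\ \Pi_K\tilde u.$$
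Since $k\le1/h$, all the curves lie within $CK^{-2\delta}$ of $\Pi_Ku$. This improves the condition defining $t_*$. Hence $t_*=t_0+T_0$, and (7.1) follows.

Apply (7.1) on the successive intervals, with cutoffs $K_0=K$ and $K_{i+1}=\lfloor K_i^{\delta/2}\rfloor$. Since $K_i^{-\delta}\le K_{i+1}^{-2}$, each conclusion supplies the next hypothesis. Since $\log K_n\gtrsim\ell$, all the required events hold w.h.p. Thus
$$\sup_{[0,T]}\|\Pi_{K_n}(u-\tilde u)\|\le K_n^{-2}.$$
The frequencies above $K_n$ are controlled by (2.8). ∎

### 7.2. Proof of Theorem 1

Let $\mathcal E_n=\{\phi:|V_N(\phi)-V_\infty(\phi)|\le1\text{ for all }N\ge n\}$. By (2.6), $\rho(\mathcal E_n^c)\lesssim e^{-c(\log n)^2}$. On $\mathcal E_n$ we have $\rho\le C\rho_N$ for all $N\ge n$. Invariance of $\rho_N$ then gives the following fact.

> $(*)$ If the law of $\phi$ is at most a constant times $\rho|_{\mathcal E_n}$, then the solutions $\Phi_N(\cdot)\phi$, $N\ge n$, are admissible. Their bounds depend only on that constant.

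**Existence.** Let $\phi$ have law $\rho$, and put $u_N=\Phi_N(\cdot)\phi$. Condition on $\mathcal E_n$, with $n$ large. By $(*)$, (2.9) and Proposition 10, for $N'\ge N\ge n$,
$$\mathbb P\Big(\sup_{|t|\le T}\|u_N-u_{N'}\|_{H^{-s}}>N^{-\gamma(R,T,s)}\Big)\le \frac CR+C_Re^{-c_R(\log N)^2}.$$
Let $N$, then $R$, then $n$ tend to infinity. We see that $u_N$ converges in probability in $C(\mathbb R;\mathcal X)$. The limit $u$ is a measurable function of $\phi$.

Since $\Phi_N(t)$ preserves $\rho_N$, and $\rho_N\to\rho$ in total variation, $u(t)$ has law $\rho$ for every $t$.

We now pass to the limit in the equation. By (2.6), on $\mathcal E_n$, both $\mathcal N_N(u_N)-\mathcal N_J(u_N)$ and $\mathcal N_\infty(u)-\mathcal N_J(u)$ are $O(J^{-c})$ in mean in $L^1([-T,T];H^{-1})$, uniformly in $N\ge J$. For fixed $J$, the map $\mathcal N_J$ is continuous. So $u$ solves (1.3) and is admissible of order $\infty$.

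**Almost sure convergence and uniqueness.** Let $\tilde u$ be any admissible solution of (1.3). Condition on the event that $\tilde u(0)\in\mathcal E_n$ and that the density of its law with respect to $\rho$, evaluated at $\tilde u(0)$, is at most $n$. These events increase to full probability.

After conditioning, $\tilde u$ is still admissible, and $(*)$ applies to $\tilde u(0)$. Apply Proposition 10 to $\tilde u$ and $\Phi_N(\cdot)\tilde u(0)$, with $K=N$. By Borel–Cantelli, almost surely on the event $\{\sup_{|t|\le T}\mathcal R(\tilde u(t))\le R\}$,
$$\sup_{|t|\le T}\|\tilde u(t)-\Phi_N(t)\tilde u(0)\|_{H^{-s}}\le N^{-\gamma}\quad\text{for all large }N.\tag{7.2}$$
By (2.9), these events also increase to full probability as $R\to\infty$. Taking $\tilde u=u$ gives the convergence and the rate in (a). For general $\tilde u$, (7.2) gives (c).

**The invariant set.** Let $\Sigma$ be the Borel set of all $\phi$ with the following three properties.

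1. The limit $u(t)=\lim_N\Phi_N(t)\phi$ exists in $C(\mathbb R;\mathcal X)$.
2. The sequence $\mathcal N_J(u)$ converges in $C(\mathbb R;\mathcal X)$, and $u$ solves (1.3).
3. $\Phi_N(t)u(t_0)\to u(t_0+t)$ in $\mathcal X$, locally uniformly in $(t_0,t)$.

Put $\Phi(t)\phi=u(t)$. These properties imply $\Phi(t)\Sigma\subset\Sigma$ and $\Phi(t)\Phi(t_0)=\Phi(t+t_0)$. We already know that $u(t)$ has law $\rho$. It remains to show that $\rho(\Sigma)=1$.

Property 1 has been proved. Property 2 follows from Lemma 4, applied to $\|\mathcal N_{J'}-\mathcal N_J\|_{H^{-s}}$ for $J\le J'\le2J$, and Borel–Cantelli.

For property 3, fix integers $T,R\ge1$ and $s>0$. Work on the event that $\mathcal R(u)\le R$ on $[-2T,2T]$. Choose $k>2C_*(R+1)T+12$.

For each $t_0\in N^{-k}\mathbb Z\cap[-T,T]$, condition on $u(t_0)\in\mathcal E_N$. Apply Proposition 10 to $u(t_0+\cdot)$ and $\Phi_N(\cdot)u(t_0)$, with $K=N$. There are polynomially many grid points. So by (5.2), (2.7) and Borel–Cantelli, almost surely, for all large $N$ and all grid points $t_0$:

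- $\sup_{|t|\le T}\|\Phi_N(t)u(t_0)-u(t_0+t)\|_{H^{-s}}\le N^{-\gamma}$;
- $u(t_0)\in\mathcal G_N$;
- $\|\Pi_N(u(t_0')-u(t_0))\|\le N^{3-k/2}$ whenever $|t_0'-t_0|\le N^{-k}$.

By the first bound and (4.10), $\mathcal R_N\le R+1$ along $\Phi_N(t)u(t_0)$. Proposition 8 and the choice of $k$ then give
$$\sup_{0\le t\le T}\big\|\Pi_N\big(\Phi_N(t)u(t_0')-\Phi_N(t)u(t_0)\big)\big\|\le1/N.$$
The modes above $N$ evolve linearly, and they tend to zero in $H^{-s}$ uniformly in $t_0'$. Together with the uniform continuity of $u$ on compact intervals and time reversal, this proves property 3. ∎

### 7.3. Proof of Corollary 2

Take $m=1$ and $U_N=2(\sigma_N-\bar\sigma_N)$. Then
$$\mathcal N_N(\phi)=(|\Pi_N\phi|^2-2\bar\sigma_N)\Pi_N\phi,\qquad e^{i(2\bar\sigma_N-1)t}v_N(t)=\Pi_N\Phi_N(t)\phi.$$
It suffices to check (1.1). The $L^\infty$ bound follows from $\sigma_N\lesssim\log N$.

Let $d(x)=\min(1,\operatorname{dist}(x,\partial M))$. The interior Weyl law [Hö, §17.5] states that
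$$\Big|\sum_{\lambda_j\le\lambda}e_j(x)^2-\frac{\lambda^2}{4\pi}\Big|\lesssim\frac{\lambda^2}{1+\lambda d(x)}.$$
It uses the wave kernel only for times less than $d(x)$, so it holds for both boundary conditions. The right side is $O(\lambda^{3/2})$ in $L^2(M)$. Summation by parts gives
$$\sigma_N-\sigma_J=\frac1{2\pi}\log(N/J)+O_{L^2}(J^{-1/2}).$$
Subtracting the mean yields $\|U_N-U_J\|\lesssim J^{-1/2}$, and Theorem 1 applies. ∎
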